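# Which intersections of three quadrics in $\mathbb P^7$ are rational?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth complex intersection of three quadrics in $\mathbb P^7$ is rational if and only if it contains a surface of odd degree. More generally, a smooth quadric surface bundle over $\mathbb P^2$ with discriminant of degree at least 8 is rational if and only if it has a rational section. The main tool is a blowup theorem valid in all dimensions: convergence of quantum cohomology, and integrality of its Stokes filtrations, are preserved by blowing up and blowing down.

## 1. Introduction

We work over $\mathbb C$. Hassett, Pirutka and Tschinkel [HPT2] proved that a very general smooth intersection of three quadrics in $\mathbb P^7$ is not stably rational, and that the rational ones are dense. They had proved the same for hypersurfaces of bidegree $(2,2)$ in $\mathbb P^2\times\mathbb P^3$ [HPT1]. We determine exactly which members of these two families are rational.

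**Theorem A.** *For every smooth complete intersection $X\subset\mathbb P^7$ of three quadrics, the following are equivalent:*

1. *$X$ is rational;*
2. *$X$ contains a surface of odd degree;*
3. *$H^4(X,\mathbb Z)$ contains a Hodge class of odd degree.*

Smooth intersections of three quadrics are irrational in dimensions 1, 2 and 3 (see [Be]) and rational in dimensions at least 5. So Theorem A completes their classification by rationality.

A *smooth quadric surface bundle* $\pi:Q\to B$ is a smooth divisor $Q\subset\mathbb P(\mathcal E)$ defined by a quadratic form $\operatorname{Sym}^2\mathcal E\to\mathcal L$, where $\mathcal E$ has rank 4 and $\mathcal L$ has rank 1. Let $\Delta\subset B$ be its discriminant.

**Theorem B.** *Let $\pi:Q\to B$ be a smooth quadric surface bundle over a smooth projective rational surface. Suppose that $\Delta$ and $2K_B+\Delta$ are ample. Then $Q$ is rational if and only if $\pi$ has a rational section.*

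For $B=\mathbb P^2$ the hypothesis says $\deg\Delta\ge 8$, and it covers every smooth $(2,2)$ hypersurface in $\mathbb P^2\times\mathbb P^3$. The bound is sharp: in degree 6 there are rational examples without a section [ABBV].

In §3 we call a smooth projective variety $Y$ *tame* if its even big quantum cohomology converges and its generic Stokes filtrations are compatible with topological K-theory and the Hodge decomposition. The graded pieces then form a multiset $\operatorname{At}(Y)$ of lattices with Euler pairings.

**Theorem C.** *Let $\tilde Y$ be the blowup of a smooth projective variety $Y$ along a smooth connected subvariety $Z$ of codimension $r\ge2$.*

1. *The even big quantum cohomology of $\tilde Y$ converges if and only if those of $Y$ and $Z$ do.*
2. *$\tilde Y$ is tame if and only if $Y$ and $Z$ are tame. In that case $\operatorname{At}(\tilde Y)=\operatorname{At}(Y)+(r-1)\operatorname{At}(Z)$.*

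### Previous results and what is new

The rationality constructions in Theorems A and B are known [HPT1, HPT2]; see also [Oh] for odd-degree criteria. The specialization method gives irrationality of very general members [HPT1, HPT2, Sch].

Katzarkov, Kontsevich, Pantev and Yu [KKPY] derived birational invariants, called Hodge atoms, from Iritani's formal blowup theorem [Ir3]. Guéré's integral refinement [Gu] constrains the transcendental lattice of a rational fourfold; see also [Fa]. The idea of comparing the Euler lattice of a twisted surface with those of untwisted surfaces appears in [ACG+], where it is attributed to Donagi and Pantev and applied to very general $X$. For conic bundle threefolds, an atomic irrationality criterion is proved in [CKPZ].

Compatibility of Stokes filtrations with K-theory belongs to the Dubrovin and Gamma conjectures [GGI, SaSh]. For blowups it is conjectural in [Ir3, §1.1]. It was proved for certain toric blowups in [Ir2], and for the quantum product counting only exceptional curves in [ShSh].

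The new results are Theorem C, with no Fano, semisimplicity or toric hypothesis, and the necessity statements in Theorems A and B for **every** smooth member. We make no claim about stable rationality.

## 2. Euler lattices

An *Euler lattice* is a free abelian group $\Lambda$ of finite rank with a unimodular bilinear form $\chi$, not necessarily symmetric, and a grading $H=\Lambda\otimes\mathbb C=\bigoplus H_k$ such that $\chi(H_k,H_l)=0$ for $k+l\ne0$. Its *Serre operator* $S$ is defined by $\chi(a,b)=\chi(b,Sa)$.

Let $Y$ be smooth, connected and projective of dimension $n$. We write $\deg$ for half the cohomological degree. The Euler lattice $\mathbf K(Y)$ is given by
$$H(Y)=H^{\rm even}(Y,\mathbb C),\qquad \Lambda(Y)=\operatorname{ch}K^0_{\rm top}(Y),\qquad \chi(a,b)=\int_Y\big((-1)^{\deg}a\big)\,b\operatorname{td}_Y,$$
with $H^{p,q}$ in degree $p-q$. Unimodularity is Poincaré duality in K-theory. The Serre operator is multiplication by $(-1)^ne^{K_Y}$.

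A subspace $A\subset H$ is *admissible* if it is graded, it is spanned by $A\cap\Lambda$, and $\chi$ is unimodular on $A\cap\Lambda$. Its right orthogonal $A^\perp=\{b:\chi(A,b)=0\}$ and its left orthogonal are then admissible, and each is a complement to $A$ over $\mathbb Z$. For admissible $A'\subset A$, we make $A/A'$ an Euler lattice by identifying it with $A\cap A'^\perp$.

A flag is *admissible* if its members are. Its successive quotients are its *factors*. A refinement of an admissible flag is admissible exactly when the induced flags on the factors are admissible, and its factors are then theirs.

**Lemma 1.** *Let $H=A_1\oplus\dots\oplus A_m$ with $\chi(A_j,A_i)=0$ for $j>i$. Form a flag by adding the $A_i$ one at a time, in any order. This flag is admissible if and only if all $A_i$ are. In that case the natural maps identify the $A_i$ with its factors.*

*Proof.* Sums of admissible $A_i$ are admissible, because their Gram matrices are block triangular.

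Consider the step $A^-\oplus A^+\subset A^-\oplus A_j\oplus A^+$, where $A^-$ and $A^+$ collect the earlier summands of index below and above $j$. In the larger space the right orthogonal of $A^+$ is $A^-\oplus A_j$. Inside that, the left orthogonal of $A^-$ is $A_j$. This gives the converse by induction.

Finally, the projection of $a\in A_j$ to $(A^-\oplus A^+)^\perp$ has the form $a-a^-$ with $a^-\in A^-$, and $\chi(a-a^-,b-b^-)=\chi(a,b-b^-)=\chi(a,b)$. ∎

## 3. Growth flags

### The quantum connection

Write $\tau\in H(Y)$ as $\tau_0+\tau_2+\tau'$, with components in $H^0$, $H^2$ and $H^{\ge4}$. With $(\,,)$ the Poincaré pairing, the quantum product is
$$(a\star b,c)=\sum_{d,m}\frac{e^{\tau_2\cdot d}}{m!}\langle a,b,c,\tau',\dots,\tau'\rangle_{0,m+3,d}.\tag{1}$$
Let $\mathcal U\subset H(Y)$ be the interior of the set where these series, expanded into monomials, converge absolutely. It is connected, by logarithmic convexity. We call $Y$ *convergent* if $\mathcal U\neq\emptyset$.

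Put $E=c_1(Y)+(1-\deg)\tau$, $U=E\star$ and $\mu=\deg-n/2$. Flat sections of the quantum connection satisfy
$$z\,\partial_a s=-a\star s,\qquad z^2\partial_zs=(U-z\mu)s.\tag{2}$$
The first equation has a standard fundamental solution
$$L=\Big(1+\sum_{d\ne0}L_d(\tau',z)e^{\tau_2\cdot d}\Big)e^{-\tau/z},$$
with $L=1+O(z^{-1})$ and $L1=1-\tau/z+O(z^{-2})$. It converges on $\mathcal U\times\mathbb C^*$, by the usual majorant argument at a regular singular point, applied in an ample direction.

Let $\hat\Gamma_Y=\prod\Gamma(1+\delta_i)$, where the $\delta_i$ are the Chern roots of $T_Y$. Put
$$a^\Gamma=\hat\Gamma_Y(2\pi i)^{\deg}a,\qquad s(a)=Lz^{-\mu}z^{c_1}a^\Gamma .$$
Then $a\mapsto s(a)$ identifies $H(Y)$ with the solutions of (2), and
$$\big(s(a)(e^{-\pi i}z),\,s(b)(z)\big)=(2\pi)^n\chi(a,b).\tag{3}$$
See [Ir1, GGI].

### Two classical facts

Consider a system $z^2\partial_zs=(U-z\mu)s$ with constant matrices. Below, $u$ runs over the distinct eigenvalues of $U$. We use the splitting theorem and the Hukuhara–Turrittin theorem in the following forms [Ba, Wa].

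**(F1)** Suppose the numbers $\operatorname{Im}(ue^{-i\theta})$ are distinct. Then the solution space is a direct sum $\bigoplus A_u$, where $\dim A_u$ is the multiplicity of $u$. Every nonzero $s\in A_u$ satisfies
$$\log\|s(z)\|=-\operatorname{Re}(u/z)+o(1/|z|)\qquad(z\to0,\ |\arg z-\theta|\le\pi/2).$$
If there are $\dim A_u$ independent formal solutions in $e^{-u/z}H((z))[\log z]$, they are the asymptotic expansions on this sector of a basis of $A_u$.

**(F2)** On every sufficiently narrow sector, a formal isomorphism between two such systems is the asymptotic expansion of a holomorphic isomorphism between them.

### Tame varieties

For $\tau\in\mathcal U$ and $\theta\in\mathbb R$, put
$$\nu(a)=\limsup_{z\to0,\ \arg z=\theta}|z|\log\|s(a)(\tau,z)\|.$$
The subspaces $\{\nu\le c\}$ form the *growth flag* of $H(Y)$. Call $(\tau,\theta)$ *generic* if $U(\tau)$ has the largest number of distinct eigenvalues attained on $\mathcal U$, and the numbers $\operatorname{Re}(ue^{-i\theta})$ are distinct.

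**Lemma 2.** *If the growth flag is admissible for one generic $(\tau,\theta)$, it is admissible for all of them. The multiset of isomorphism classes of its factors does not depend on the generic pair.*

*Proof.* Fix $\tau$ and take a decomposition as in (F1), for a direction $\theta'$. Evaluating (3) on $\arg z=\theta'+\pi/2$ gives
$$\chi(A_u,A_{u'})=0\quad\text{if }\operatorname{Im}(ue^{-i\theta'})<\operatorname{Im}(u'e^{-i\theta'}).$$
Every generic growth flag with $|\theta-\theta'|<\pi/2$ consists of partial sums of the $A_u$. So Lemma 1 gives independence of $\theta$.

By the first equation in (2), $\nu(a)$ is locally Lipschitz in $\tau$ for $a\ne0$. Near a generic point it takes values among the distinct continuous functions $-\operatorname{Re}(u(\tau)e^{-i\theta})$. Hence the flag is locally constant there. The $\tau$ with the largest number of eigenvalues form the complement of a proper analytic subset of $\mathcal U$, and this complement is connected. ∎

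**Definition.** $Y$ is *tame* if it is convergent and its generic growth flags are admissible. In that case $\operatorname{At}(Y)$ is the multiset of their factors, which we call *atoms*.

## 4. From formal to analytic isomorphisms

### Boundary charts

Let $\omega$ be a nef integral class such that $N\omega+c_1(Y)$ is ample for some $N>0$. Choose $\tau^\circ\in H(Y)$, with $\tau^\circ=0$ unless $\omega$ is ample. The *boundary chart centred at $\tau^\circ$* is the substitution
$$\tau=\tau^\circ+\sigma+\omega\log t,\qquad x=(t,\sigma).$$
By the dimension axiom, a nonzero term of (1) has $m-n\le c_1\cdot d\le C(m+1)$. Therefore
$$m\le C(\|d\|+1),\qquad \|d\|\le C(\omega\cdot d+m+1).\tag{4}$$
So $\star$ becomes a formal power series in $x$.

Write $L=M(x,z)L_0(z)t^{-\omega/z}$ with $M(0,z)=1$, and put $s_0(a)=L_0z^{-\mu}z^{c_1}a^\Gamma$. The operator $L_0$ commutes with $\omega$. It equals $e^{-\tau^\circ/z}$ when $\omega$ is ample. The $s_0(a)$ solve the $z$-equation at $x=0$ and satisfy (3). We call their growth flag the *limit flag*. We have
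$$s(a)=M\,s_0(Ta),\qquad T=e^{-\omega\log t/2\pi i},\qquad M1=1-\sigma/z+O(z^{-2}).\tag{5}$$
Since $s_0(\omega a)=2\pi i\,z^{-1}\omega\, s_0(a)$, the operator $T$ preserves the limit flag.

Let $\mathfrak r=\sum x_a\partial_{x_a}$ and $P=\omega\star+(\mathfrak r\sigma)\star$. Then $P(0)=\omega$ and
$$z\,\mathfrak rM=M\omega-PM.\tag{6}$$
As $\omega$ is nilpotent, (6) determines $M\in\operatorname{End}(H)[z^{-1}][[x]]$ recursively, and $M|_{z=\infty}=1$. Equation (6) remains valid after a formal change of coordinates fixing $t$ and the origin.

**Lemma 3.** *$Y$ is convergent if and only if $\star$ converges near $x=0$. In that case small $x$ with $t\neq0$ give points of $\mathcal U$. Moreover, for each $\varepsilon>0$ there is a neighbourhood of $x=0$ on which $M$ converges for all $z\ne0$ and*
$$\|M^{\pm1}\|\le Ce^{\varepsilon/|z|}.\tag{7}$$

*Proof.* Convergence of $Y$ is equivalent to a bound $C^{\|d\|+m+1}$ on the coefficients of the monomials in (1). By (4), this bound gives absolute convergence near $x=0$.

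Conversely, suppose the series in $x$ converges and $\tau^\circ=0$. Consider the coefficient of $t^k$ times a monomial of degree $m$ in $\tau'$. By (4) it is a Laurent polynomial of degree $O(k+m+1)$ in the exponentials of the coordinates of $\tau_2$. It is bounded by $C^{k+m+1}$ on a fixed open set. Cauchy's estimates give a bound of the same form for its coefficients, as required. If $\omega$ is ample, apply the same argument to the coefficient of $t^k$. It has degree $O(k+1)$ in these exponentials, their inverses and $\tau'$.

For (7), decompose (6) into homogeneous parts in $x$:
$$(d+z^{-1}\operatorname{ad}\omega)M_d=-z^{-1}\sum_{j\ge1}P_jM_{d-j}.$$
If $(\operatorname{ad}\omega)^k=0$, then $\|z^{-1}(d+z^{-1}\operatorname{ad}\omega)^{-1}\|\le C\max(1,(d|z|)^{-k})$. Induction gives, for every $0<\alpha\le1$,
$$\|M_d\|\le(C_1|x|)^d\Big(\max_{j\le d}\frac{|z|^{-j}}{j!}\Big)^k\le(C_1|x|\alpha^{-k})^d\,e^{k\alpha/|z|}.$$
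Take $k\alpha\le\varepsilon$ and then $|x|$ small. The same argument applies to $M^{-1}$. ∎

By (5) and (7), for a fixed direction and small $x$, **the growth flag refines the limit flag**.

We also record a formula for $s_0$. Suppose $\tau^\circ=0$ and the curve classes with $\omega\cdot d=0$ are the multiples of one class $\ell$. Write $c_1=c'+m\eta$ with $c'\cdot\ell=0$ and $\eta\cdot\ell=1$. Let $\star_q$ count only these curves, with weight $q^{\eta\cdot d}$. Homogeneity gives
$$s_0(a)=z^{-\mu}z^{c'}f(z^{-m}),\quad\text{where}\quad q\partial_qf+\eta\star_qf=0,\quad f=(1+O(q))\,q^{-\eta}a^\Gamma.\tag{8}$$

### A convergent Birkhoff factorization

The next lemma is an analytic version of the formal reconstruction in [Ir3, §5.8].

**Lemma 4.** *Let $M\in\operatorname{End}(H)[z^{-1}][[x]]$ and $M'\in\operatorname{End}(H')[z^{-1}][[x]]$ equal the identity at $x=0$ and at $z=\infty$. Let $\Psi\in\operatorname{Hom}(H,H')[[x,z]]$ be invertible, put $\Psi_0=\Psi|_{x=0}$, and suppose $\Psi M=M'\Psi_0$. Assume:*

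- *$M$ converges and satisfies (7) as in Lemma 3;*
- *on a disc $\mathbb D$ about $z=0$ there is an invertible $C^\infty$ matrix $\psi$ with Taylor series $\Psi_0$, such that $\bar\partial\psi$ and all its derivatives are $O(e^{-c/|z|})$ for some $c>0$.*

*Then $M'$ converges for small $x$ and all $z\in\mathbb P^1\setminus0$. Moreover $R=M'\psi M^{-1}$ and $R^{-1}$ are bounded near $(x,z)=(0,0)$.*

*Proof.* Let $\mathcal V$ be a small ball about $x=0$. Glue the trivial $C^\infty$ bundle $H$ on $\mathcal V\times\mathbb D$ to the trivial holomorphic bundle $H'$ on $\mathcal V\times(\mathbb P^1\setminus0)$ by $\psi M^{-1}$. In the first chart the $\bar\partial$-operator is
$$\bar\partial+M\psi^{-1}(\bar\partial\psi)M^{-1}.$$
By (7) with $\varepsilon\ll c$ and Cauchy's estimates, it extends smoothly across $z=0$. It is integrable by continuity. We obtain a holomorphic vector bundle on $\mathcal V\times\mathbb P^1$.

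At $x=0$ the constant frame of $H'$ trivializes this bundle. Since $H^1(\mathbb P^1,\mathcal O)=0$, the frame extends to a global frame $\Theta$ after shrinking $\mathcal V$. Normalize it by $\Theta(x,\infty)=1$. Then $\Theta$ is an invertible holomorphic matrix on $\mathcal V\times(\mathbb P^1\setminus0)$, and $M\psi^{-1}\Theta$ is smooth and invertible on $\mathcal V\times\mathbb D$.

It follows that each Taylor coefficient of $\Theta$ in $x$ has at most a pole at $z=0$. Hence $\Theta\in\operatorname{End}(H')[z^{-1}][[x]]$. The expansion of $M\psi^{-1}\Theta$ is
$$M\Psi_0^{-1}\Theta=\Psi^{-1}M'\Theta,$$
and it has no negative powers of $z$. So $M'\Theta$ has none either, and equals its value $1$ at $z=\infty$. Thus $M'=\Theta^{-1}$ and $R^{-1}=M\psi^{-1}\Theta$. ∎

## 5. Blowups

Let $\varphi:\tilde Y\to Y$ be the blowup, $j:D\to\tilde Y$ the exceptional divisor and $\varpi:D\to Z$ the projection. We omit $\varpi^*$ from the notation. Put $p=-[D]$. Let $\rho_1,\dots,\rho_r$ be the Chern roots of the normal bundle $N$ of $Z$, and put
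$$\rho=c_1(N),\qquad w(\xi)=\prod(\xi+\rho_i),\qquad \log\lambda_k=-\frac{(2k+1)\pi i}{r-1}\quad(k\in\mathbb Z).$$
Thus $w(p)=0$ on $D$. Give $z^a(\log z)^b\alpha$ the *weight* $a+\deg\alpha$.

### Iritani's theorem

Fix an ample integral class $\omega$ on $Y$. Its pullbacks define boundary charts for $Y$, $Z$ and $\tilde Y$. We use [Ir3, Theorems 1.1 and 5.18], summarized in [Ir4, §2, (a)–(e)]. There we set the odd variables to zero, the exceptional Novikov variable $\mathfrak q$ to 1, and the Novikov monomial of $d\in H_2(Y)$ to $t^{\omega\cdot d}$. This is allowed because the maps are homogeneous and preserve parity. The result is as follows.

**(I1)** There are points $\tau^\circ\in H^{\ge4}(Y)$ and
$$\tau_k^\circ\in(r-1)\lambda_k-\rho\log\lambda_k+H^{\ge4}(Z)\qquad(0\le k\le r-2).$$
The chart of $\tilde Y$ centred at $0$ is formally isomorphic, over the $t$-line, to the fibre product of the charts centred at these points. The isomorphism preserves origins.

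**(I2)** Put $H'=H(Y)\oplus H(Z)^{r-1}$. There is an invertible $\Psi\in\operatorname{Hom}(H(\tilde Y),H')[[x,z]]$ that intertwines the quantum connections in all directions, including $t$ and $z$.

**(I3)** The $Y$-component of $\Psi_0=\Psi|_{x=0}$ is $\varphi_*$ plus terms that raise weight. For homogeneous $\alpha\in H(Y)$ and $\beta\in H(Z)$, the $k$-th $Z$-component sends $\varphi^*\alpha$ to terms of weight at least $\deg\alpha$. For $0\le l\le r-2$ it sends
$$j_*(p^l\beta)\longmapsto C_k\lambda_k^l\beta+(\text{terms of weight}>\deg\beta),\qquad C_k\ne0.$$

Let $M,s_0$ refer to $\tilde Y$, and let $M',s_0'$ refer to the direct sum. Uniqueness in the recursion (6) gives $\Psi M=M'\Psi_0$.

### Proof of Theorem C(1)

By (F2), lift $\Psi_0$ to holomorphic isomorphisms $\psi_\alpha$ on finitely many sectors covering a punctured disc. On overlaps, $\psi_\alpha\psi_\beta^{-1}-1$ is a horizontal endomorphism of the direct sum at $x=0$, and it is asymptotic to zero.

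Each summand has the explicit fundamental solution $e^{-\tau^\circ/z}z^{-\mu}z^{c_1}$, with the appropriate centre. So each block of this endomorphism is $e^{(u-u')/z}$ times a polynomial in $z^{\pm1/2}$ and $\log z$. Being asymptotic to zero, it is exponentially small on closed subsectors. Patching the $\psi_\alpha$ with a partition of unity in $\arg z$ therefore gives a matrix $\psi$ as in Lemma 4. We may arrange that $\psi$ equals one $\psi_\alpha$ near any prescribed ray.

Suppose $\tilde Y$ is convergent. Lemmas 3 and 4 show that $M'$ converges. By the last formula in (5), the change of coordinates converges, so it is a local biholomorphism. The quantum products of $Y$ and $Z$ are recovered by differentiating the $z^{-1}$-coefficient of $M'$. They converge, and Lemma 3 shows that $Y$ and $Z$ are convergent.

For the converse, use the coordinates of the product chart and apply the same argument to $\Psi^{-1}$ and $\psi^{-1}$. ∎

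### The limit flag

Choose a small $\theta>0$ such that $0$ and the $r-1$ numbers $\operatorname{Re}(\lambda_ke^{-i\theta})$ are distinct. Let $k$ now range over the $r-1$ consecutive integers with
$$-(r-1)\le2k+1<r-1.$$
Define $J_k:H(Z)\to H(\tilde Y)$ by $J_kb=j_*\big(b\,e^{kp}(e^p-1)/p\big)$. This is the map induced by $\mathcal G\mapsto j_*(\varpi^*\mathcal G\otimes\mathcal O_D(k))$.

By Orlov's theorem [Or], $\varphi^*$ and the $J_k$ embed $\mathbf K(Y)$ and $\mathbf K(Z)$ isometrically. Their images form a semiorthogonal decomposition of $\mathbf K(\tilde Y)$, with $\varphi^*H(Y)$ placed between the indices $k<0$ and $k\ge0$.

Choose $\psi$ holomorphic and horizontal near the ray $\theta$. Define a linear isomorphism $\mathcal C:H(\tilde Y)\to H'$ by $\psi\, s_0(a)=s_0'(\mathcal Ca)$ there. It preserves the limit flags.

**Lemma 5.** *The limit flag of $\tilde Y$ consists of partial sums of $\varphi^*H(Y)$ and the $J_kH(Z)$. On its factors, $\mathcal C$ induces the maps $\varphi^*a\mapsto a$ and $J_kb\mapsto C'_k\,e^{m_k\rho}b$, with $C'_k\in\mathbb C^*$ and $m_k\in\mathbb Z$.*

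*Proof.* We solve (8) by Mellin–Barnes integrals; compare [ShSh]. Here $\eta=p$, $m=r-1$ and $c'=\varphi^*c_1(Y)$.

Two-pointed exceptional curves of degree $d$ have virtual dimension $n-1+d(r-1)$. They evaluate into $D\times_ZD$, which has dimension $n+r-2$. So only lines contribute, and they are unobstructed. This gives
$$p\star_qj_*\beta=j_*\big(p\beta-q\,\varpi_*(p\beta)\big).$$

Let $\Phi$ be an $H(Z)$-valued function with $\xi\Phi(\xi)=-w(\xi)\Phi(\xi-1)$, and put
$$I[\Phi]=\frac1{2\pi i}\int_{\operatorname{Re}\xi=1/2}j_*\Big(\frac{\Phi(\xi)}{\xi-p}\Big)q^{-\xi}\,d\xi .$$
Since $\varpi_*\frac p{\xi-p}=\frac{\xi}{w(\xi)}$, shifting the contour by 1 gives
$$(q\partial_q+p\star_q)I[\Phi]=-j_*\operatorname{Res}_{\xi=0}\big(\Phi(\xi)q^{-\xi}\big)\tag{9}$$
for each of the functions
$$\Phi_Y=\Gamma(-\xi)\prod_i\frac{\Gamma(1+\xi+\rho_i)}{\Gamma(1+\rho_i)},\qquad \Phi_k=2\pi i\,b^\Gamma\,e^{(2k+1)\pi i\xi}\,\frac{\prod_i\Gamma(1+\xi+\rho_i)}{\Gamma(1+\xi)}.$$
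The integrals converge for $|\arg q|<(r+1)\pi/2$ and for $|\arg q-(2k+1)\pi|<(r-1)\pi/2$, respectively. We continue them analytically.

*The summand $Y$.* Since $p\star_q1=-j_*1$, equation (9) shows that $1+I[\Phi_Y]$ solves the differential equation in (8). Put $g(\xi)=-\xi\Phi_Y(\xi)$. Moving the contour to the left gives the leading term
$$1-j_*\frac{g(p)q^{-p}-1}{p}=q^{-p}\,\hat\Gamma_{\tilde Y}/\varphi^*\hat\Gamma_Y\qquad(q\to0).$$
The equality is the blowup formula for multiplicative characteristic classes [Fu, §15.4]. So the solution belonging to $\varphi^*a$ is $\varphi^*(a^\Gamma)(1+I[\Phi_Y])$.

Moving the contour to the right expands $I[\Phi_Y]$ in negative integer powers of $q$ as $q\to\infty$. Hence $s_0(\varphi^*a)$ has an asymptotic expansion on the ray $\theta$ with no exponential factor. Its part of lowest weight is $\varphi^*(z^{-\mu}z^{c_1(Y)}a^\Gamma)$. By (I3) and (I1), the $Y$-component of $\mathcal C\varphi^*a$ is $a$.

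*The summands $Z$.* By (9), $I[\Phi_k]$ is a solution. Its leading term at $q=0$ is $q^{-p}j_*\Phi_k(p)$. This equals $q^{-p}(J_kb)^\Gamma$, because
$$\hat\Gamma_{\tilde Y}|_D=\hat\Gamma_Z\,\Gamma(1-p)\prod_i\Gamma(1+p+\rho_i),\qquad \Gamma(1-p)\frac{e^{2\pi ip}-1}p=\frac{2\pi i\,e^{\pi ip}}{\Gamma(1+p)}.$$

Put $y=\lambda_k/z$. Our choice of $k$ gives $|\arg y|<\pi$ on the ray $\theta$. In that range Barnes' expansion of the Meijer function $G^{r,0}_{1,r}$ [Lu, §5.7] reads
$$\int\frac{\prod_i\Gamma(\xi+\rho_i)}{\Gamma(1+\xi)}\,y^{-(r-1)\xi}d\xi\ \sim\ C\,e^{-(r-1)y}\,y^{\rho-r/2}\big(1+O(y^{-1})\big),\qquad C\ne0.$$
This is a full expansion in $y^{-1}$. It is locally uniform in the $\rho_i$, so it holds for nilpotent $\rho_i$.

Write $w(\xi)/(\xi-p)=\sum_{l=0}^{r-1}p^lw_l(\xi)$, with $w_l$ monic of degree $r-1-l$. Multiplying the integrand by $\xi$ applies $-(r-1)^{-1}y\partial_y$, which multiplies the leading term by $y$. Thus (8) gives
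$$s_0(J_kb)\sim C\,e^{-(r-1)\lambda_k/z}\sum_{l=0}^{r-1}\lambda_k^{-l}j_*(p^l\beta_l),$$
with a new constant $C\ne0$. Every $\beta_l$ has the same part of lowest weight,
$$\beta=z^{-\mu_Z}z^{c_1(Z)}\lambda_k^{\rho}\,b^\Gamma.$$
The Orlov summands therefore have distinct growth rates, which proves the first assertion.

Let $\bar k\in\{0,\dots,r-2\}$ be congruent to $k$ modulo $r-1$, and apply the $\bar k$-th component of $\Psi_0$. By (I3), each $l\le r-2$ contributes the same nonzero multiple of $\beta$ in lowest weight. The term $l=r-1$ contributes only in higher weight, by (I3) and the identity
$$j_*\big((p^{r-1}+c_1(N)p^{r-2}+\dots+c_{r-1}(N))\beta\big)=\varphi^*(Z\hookrightarrow Y)_*\beta.$$
By (I1), the solution attached to $b'\in H(Z)$ in this summand has lowest-weight part $z^{-\mu_Z}z^{c_1(Z)}\lambda_{\bar k}^{\rho}\,b'^{\,\Gamma}$, after removing the exponential. Since $\log\lambda_k-\log\lambda_{\bar k}\in2\pi i\mathbb Z$, comparison gives $b'=C'_ke^{m_k\rho}b$. ∎

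### Proof of Theorem C(2)

By part (1), we may assume that all three varieties are convergent. Choose a small $x$ with $t\ne0$, and perturb $\theta$, so that the resulting parameters are generic for $\tilde Y$, for $Y$ and for each copy of $Z$.

By Lemmas 1 and 5, the limit flag of $\tilde Y$ is admissible, with factors $\mathbf K(Y)$ and $r-1$ copies of $\mathbf K(Z)$. The growth flag refines it. By (5),
$$R\,s(a)=s'(T^{-1}\mathcal CTa).$$
Since $R^{\pm1}$ are bounded, $T^{-1}\mathcal CT$ identifies the growth flag of $\tilde Y$ with that of the direct sum.

The maps in Lemma 5 commute with $T$. So the flags induced on the factors are the growth flag of $Y$ and growth flags of $Z$, the latter multiplied by $e^{-m_k\rho}$. This multiplication is tensoring by a line bundle, hence an automorphism of $\mathbf K(Z)$. The statement about refinements in §2 finishes the proof. ∎

**Corollary 6.** *Let $Y$ be a smooth projective variety that has dimension at most 2, or is rational of dimension at most 4. Then $Y$ is tame. Every atom of $Y$ is isomorphic to $\mathbf K(W)$ for some $W$ with $\dim W\le2$ and $K_W$ nef.*

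*Proof.* For such a $W$, all genus-zero invariants of nonzero degree vanish. For surfaces this holds because the unpointed virtual dimension $-K_W\cdot d-1$ is negative. So $U$ has one eigenvalue and $\operatorname{At}(W)=\{\mathbf K(W)\}$.

Projective space is convergent [Zi, Theorem 1]. At $\tau=0$ it has $n+1$ distinct eigenvalues. The section $s(\operatorname{ch}\mathcal O(k))$ has exponential factor $e^{-(n+1)y}$, where $y=e^{-2\pi ik/(n+1)}/z$, whenever $|\arg y|<\pi$. This is Barnes' expansion for $\Gamma(\xi)^{n+1}$; see [GGI, §5]. So $n+1$ consecutive line bundles split the growth flag. By Lemma 1, $\mathbb P^n$ is tame and all its atoms are $\mathbf K(\mathrm{pt})$.

For $\mathbb P^1\times C$ with $g(C)\ge1$, the series (1) is finite, because no rational curve passes through two general points. The fibre class acts nilpotently, so $U$ has at most two eigenvalues. At $\tau=0$ the system is the tensor product of those of $\mathbb P^1$ and $C$. So $\mathbb P^1\times C$ is tame, with two atoms $\mathbf K(C)$.

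Theorem C and the classification of surfaces now cover dimension at most 2. For a rational $Y$ of dimension at most 4, apply Theorem C along a projective weak factorization [AKMW] between $Y$ and projective space. All centres have dimension at most 2. ∎

## 6. Proof of Theorem B

A rational section makes $Q$ rational. Assume conversely that $Q$ is rational, hence tame. We will identify one atom of $Q$ and its point class. By Corollary 6 this atom comes from a surface, whose structure sheaf will produce a multisection of odd degree.

### Step 1. The vertical quantum product

The singular points of $Q$ over $b\in B$ would be the common zeros, in the projectivized kernel of the form, of its two first derivatives. So smoothness forces rank at least 2 everywhere. Rank 2 occurs at only finitely many points: along a curve of such points one derivative would vanish on the kernel. Smoothness also makes $\Delta$ smooth at points of rank 3.

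Thus $\pi$ is flat and its fibres are integral outside a finite set. The discriminant of the generic fibre is not a square, so that fibre has Picard rank 1. Put
$$\eta=c_1(\mathcal O(1))+\tfrac12c_1(\mathcal L),\qquad\delta=\tfrac12[\Delta]=2c_1(\mathcal L)-c_1(\mathcal E),\qquad\kappa=K_B+\delta .$$
Here $\mathbb P(\mathcal E)$ parametrizes lines, and we omit $\pi^*$. Then
$$H^2(Q,\mathbb C)=H^2(B,\mathbb C)\oplus\mathbb C\eta,\qquad c_1(Q)=2\eta-\kappa,\qquad\pi_*\eta^2=2,\qquad\pi_*\eta^3=2\delta.$$
Write $H=H(Q)$ and $H_B=H(B)$, and let $H_B^+$ be the ideal of classes of positive degree. Poincaré duality gives
$$H=(H_B\oplus H_B\eta\oplus H_B\eta^2)\oplus V,$$
where $V\subset H^4(Q)$ is the orthogonal complement of the first summand. The space $V$ is killed by $\eta$, by $H_B^+$ and by $\pi_*$. Also $\eta^3=\delta\eta^2+c\eta$ for some $c\in H^4(B)$.

Use the boundary chart with $\omega=\kappa$ and $\tau^\circ=0$. Since $\kappa$ is ample on $B$, only vertical curves survive at $t=0$. There the product is $H_B$-bilinear.

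Two-pointed vertical curves of degree $d$ have virtual dimension $3+2d$, and $\dim Q\times_BQ=6$. So only lines contribute to $\eta\star_q$. Pairs of points on a vertical line form the zero divisor of the polar bilinear form in $Q\times_BQ$, of class $\eta_1+\eta_2$. This divisor has no component over $\Delta$. Over $B\setminus\Delta$ it is reduced, and the unobstructed space of two-pointed lines maps birationally onto it. Hence
$$\eta\star_q\alpha=\eta\alpha+q\big(\eta\,\pi_*\alpha+\pi_*(\eta\alpha)\big).\tag{10}$$

At $x=0$, where $q=1$, this gives
$$\eta\star V=0,\qquad\eta^{\star2}=\eta^2+2,\qquad\eta^{\star3}=\delta\eta^{\star2}+(4+c)\eta.$$
So $U=2\eta\star-\kappa$ has eigenvalues $4,0,-4$. The idempotent for the eigenvalue $0$ is $\mathbf e=1-(\eta^{\star2}-\delta\eta)/(4+c)$. It satisfies
$$\eta\star\mathbf e=0,\qquad\mathbf e\star H=H_B\mathbf e\oplus V,\qquad\mu\mathbf e\equiv-1\pmod{H_B^+H}.\tag{11}$$
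The last formula follows from $\mathbf e\equiv\frac12-\frac14\eta^2$.

Take $\theta=\pi/4$. Write the limit flag as $\mathcal F_-\subset\mathcal F_0\subset H$, where $\mathcal F_-=\{\nu<0\}$ and $\mathcal F_0=\{\nu\le0\}$. Generic growth flags refine it, so it is admissible. Put $G=\mathcal F_0/\mathcal F_-$.

### Step 2. $G$ is an atom of $Q$

We must show that the eigenvalue $0$ does not split for small $x$. Extend $\mathbf e$ to a holomorphic idempotent $\mathbf e(x)$. Flatness of (2) gives $\partial_aU=a\star+[a\star,\mu]$, and therefore
$$\partial_a\operatorname{tr}(\mathbf e\star U^m)=m\operatorname{tr}\big((\mathbf e\star a)\star U^{m-1}\big).$$

Let $N_m(x)=\sum(u_i-\bar u)^m$. Here the $u_i$ are the eigenvalues near $0$, with multiplicity, and $\bar u$ is their mean. This is a polynomial in the traces above, homogeneous and invariant under translation of the $u_i$. So $\partial_aN_m$ depends only on $\mathbf e\star a$, and
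$$\partial_EN_m=mN_m,\qquad\partial_{\mathbf e}N_m=0,\qquad\partial_\kappa N_m=t\partial_tN_m.\tag{12}$$
The last identity holds by the definition of the chart.

Consider the vector field $\mathbf w=\mathbf e\star(E+\kappa)$. It vanishes at $x=0$ by (11). Since $\mathbf w=\mathbf e\star\mathbf w$, its derivatives there lie in $\mathbf e\star H$. On $t=0$ the operator $\kappa\star$ is cup product. So at $x=0$, for $a\in\mathbf e\star H$,
$$\partial_a\mathbf w=\mathbf e\star(\partial_aU)\mathbf e=a+a\star\mu\mathbf e-\mathbf e\star\mu a.$$
For $a=b\mathbf e$ with $b\in H_B$ homogeneous, this equals $(1-\deg b)a$. For $a\in V$ it is zero, by (11).

Choose a linear form $\epsilon$ on $H$ that equals 1 on $\mathbf e(0)$ and vanishes on $H_B^+\mathbf e(0)\oplus V$. Put
$$\Xi=\mathbf w-\epsilon(\mathbf w)\mathbf e-t\partial_t.$$
This vector field vanishes at $x=0$. By the calculation above, every eigenvalue of its linear part is $0$ or $-1$. On the other hand, (12) gives $\Xi N_m=mN_m$.

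If $N_m\neq0$ for some $m\ge1$, its lowest homogeneous part would be an eigenvector of the linear part of $\Xi$ with positive eigenvalue $m$. This is impossible. So all $N_m$ vanish, all $u_i$ coincide, and $G\in\operatorname{At}(Q)$.

### Step 3. The Serre operator of $G$

We find the formal solutions of (8) at $q=\infty$ with no exponential factor. Constants in $V$ are such solutions.

A solution $f$ in $H_B\oplus H_B\eta\oplus H_B\eta^2$ is determined by the $y_i=\pi_*(\eta^if)$ for $i=0,1,2$. With $\vartheta=q\partial_q$, equation (10) gives
$$\vartheta y_0=-y_1,\qquad\vartheta y_1=-y_2-2qy_0,\qquad\vartheta y_2=-\delta y_2-cy_1-2q\delta y_0-2qy_1.$$
Equivalently,
$$\vartheta(\vartheta^2+\delta\vartheta-c)\,y_0=4q\big(\vartheta+\tfrac12\big)y_0.$$
For each $b\in H_B$ this has a unique formal solution $y_0=q^{-1/2}(b+O(q^{-1}))$.

Since $q=z^{-2}$, we obtain $\dim G$ independent formal solutions $\hat s=z^{-\mu}z^{-\kappa}f$ with $f\in H((z))$. By (F1), asymptotic expansion identifies $G\cong A_0$ with their span. Multiplication of $a\in G$ by $b\in H_B$ corresponds to multiplication of $f$ by $(2\pi i)^{\deg}b$. Thus $G\cong H_B\oplus V$ as an $H_B$-module. Since $\mu$ has integer eigenvalues,
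$$\hat s_a(e^{-2\pi i}z)=\hat s_{e^\kappa a}(z).$$

By Lemma 1, (F1) and (3), the form on $G$ satisfies
$$(2\pi)^4\chi(a,b)=\big(\hat s_a(e^{-\pi i}z),\hat s_b(z)\big).$$
Substituting $e^{-\pi i}z$ for $z$ gives $\chi(a,b)=\chi(b,e^\kappa a)$. Hence $S_G=e^\kappa$.

Let $\iota:F\to Q$ be a smooth fibre. As $\kappa^2>0$, the space
$$(S_G-1)^2G=[F]\cdot G$$
is a line. By Corollary 6, $G\cong\mathbf K(W)$ with $\dim W\le2$. The Serre operator is the identity for a point and has eigenvalue $-1$ for a curve. So $W$ is a surface, and **the line $[F]\cdot G$ corresponds to the line spanned by the point class of $W$.**

### Step 4. A generator of this line

Write $F=\mathbb P^1\times\mathbb P^1$ and $\eta|_F=h_1+h_2$. Formula (10) restricts to quantum multiplication by $h_1+h_2$ on $F$. Also $\hat\Gamma_Q|_F=\hat\Gamma_F$. Therefore
$$\iota^*s_0(a)=z\,s^F(\iota^*a),\qquad s_0([F]a)=(2\pi i)^2z^{-1}\iota_*s^F(\iota^*a),\tag{13}$$
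where $s^F$ is taken at $\tau=0$.

On $\mathbb P^1$, the bundles $\mathcal O$ and $\mathcal O(-1)$ have exponential factors $e^{-2/z}$ and $e^{2/z}$. Taking tensor products, on $F$ we find
$$\{\nu<0\}=\mathbb C\cdot1,\qquad\{\nu\le0\}=\langle1,h_1,h_2\rangle.$$
Since $\iota^*H=\langle1,\eta,\eta^2\rangle$, the first formula in (13) gives
$$\iota^*\mathcal F_-\subset\mathbb C\cdot 1,\qquad\iota^*\mathcal F_0\subset\langle1,\eta\rangle.\tag{14}$$

Put
$$o=\operatorname{ch}\iota_*\mathcal O_F(-1,0)=[F](1-\eta/2)\in\Lambda(Q).$$
The second formula in (13) shows that $[F]\in\mathcal F_-$ and $o\in\mathcal F_0$. By (14), the image of $o$ spans $[F]\cdot G$.

If $\iota^*a=m+k\eta$, Riemann–Roch on $F$ gives
$$\chi(a,o)=\int_F(m-k\eta)(1+h_2)=-k.\tag{15}$$
In particular $\chi(\mathcal F_-,o)=0$. So $o$ lies in $\mathcal F_0\cap\mathcal F_-^\perp$, which is our model of $G$.

### Step 5. The class $o$ is primitive

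The first nonzero component of the Chern character of a topological K-class is the image of an integral class. It therefore suffices to show that $[F]$ is primitive in $H^4(Q,\mathbb Z)/\text{torsion}$. This follows once we show that
$$\pi^*:H^4(B,\mathbb Q/\mathbb Z)\to H^4(Q,\mathbb Q/\mathbb Z)$$
is injective.

The fibres of $\pi$ have torsion-free cohomology concentrated in even degrees. By the Leray spectral sequence, the kernel of $\pi^*$ is a quotient of $H^1(B,R^2\pi_*\mathbb Q/\mathbb Z)$.

For a quadric surface of rank 2 or 3, the hyperplane class generates $H^2(\,\cdot\,,\mathbb Z)$. So $R^2\pi_*\mathbb Q/\mathbb Z$ contains the constant sheaf $\mathbb Q/\mathbb Z$, and the quotient is the extension by zero of a local system $\mathcal M$ on $B\setminus\Delta$.

Now $H^1(B,\mathbb Q/\mathbb Z)=0$, because $B$ is simply connected. Also $H^1_c(B\setminus\Delta,\mathcal M)=0$, because $B\setminus\Delta$ is a smooth affine surface. This proves injectivity.

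### Step 6. The section

By Steps 3–5, the isomorphism $G\cong\mathbf K(W)$ sends $o$ to plus or minus the point class. Let $v\in\mathcal F_0\cap\mathcal F_-^\perp$ correspond to $\operatorname{ch}\mathcal O_W$. Then $v$ is the Chern character of a topological K-class, all its components are Hodge classes, and $\chi(v,o)=\pm1$.

By (14) and (15), $\iota^*v=m\pm\eta$. The second Chern class of this K-class is therefore an integral Hodge class with
$$\int_Fc_2=\int_F\big(\tfrac12\operatorname{ch}_1^2-\operatorname{ch}_2\big)=1.$$
The integral Hodge conjecture holds in degree 4 for smooth projective varieties fibred in quadrics of positive dimension over a surface [CTV, Corollaire 8.2]. Hence the generic fibre of $\pi$ has a zero-cycle of odd degree. By Springer's theorem it has a rational point. ∎

## 7. Proof of Theorem A

Let $X=\{Q_0=Q_1=Q_2=0\}$ and choose a line $\ell\subset X$. By [Be] and [HPT2, Proposition 6], $X$ is birational to
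$$Q=\Big\{(\lambda,\Pi):\ \Pi\text{ is a plane},\ \ell\subset\Pi\subset\big\{\textstyle\sum\lambda_iQ_i=0\big\}\Big\}\longrightarrow\mathbb P^2.$$

Since $X$ is smooth, every quadric of the net is smooth along $\ell$. Locally on $\mathbb P^2$, the form $\sum\lambda_iQ_i$ is therefore the orthogonal sum of two hyperbolic planes and the rank 4 form on $\ell^\perp/\ell$ that defines $Q$. A singular point of $Q$ would give a kernel vector at which all $Q_i$ vanish, that is, a singular point of $X$. So $Q$ is a smooth quadric surface bundle. Its discriminant is the octic $\det\sum\lambda_iQ_i$.

By Theorem B, $X$ is rational exactly when $Q\to\mathbb P^2$ has a rational section.

**(1)⇒(2).** A section gives a rational map $\mathbb P^2\dashrightarrow\operatorname{Gr}(3,8)$. Resolve it by $B'\to\mathbb P^2$. Let $\mathcal P\to B'$ be the resulting family of planes, and let $\zeta$ be the pullback to $\mathcal P$ of the hyperplane class of $\mathbb P^7$.

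The three quadrics define a map $\mathcal O^3\to\mathcal O(2\zeta)$ on $\mathcal P$ that kills $\mathcal O_{\mathbb P^2}(-1)$. This is a section of the rank 2 bundle $\Omega_{\mathbb P^2}(1)\otimes\mathcal O(2\zeta)$, and its zero scheme maps into $X$. Its localized top Chern class pushes forward to a 2-cycle on $X$ of degree
$$\int_{\mathcal P}c_2\big(\Omega_{\mathbb P^2}(1)\otimes\mathcal O(2\zeta)\big)\zeta^2\equiv\int_{\mathbb P^2}c_2\big(\Omega_{\mathbb P^2}(1)\big)=1\pmod2.$$
Some component of this cycle has odd degree.

**(2)⇒(1).** Put $K=\mathbb C(\mathbb P^2)$, and let $\mathcal Q\subset\mathbb P^7_K$ be the generic quadric of the net. It contains the given surface $\Sigma$ of odd degree. The codimension 2 linear section $\mathcal Q\cap\ell^\perp$ is the cone over $Q_K$ with vertex $\ell$.

The special orthogonal group of $\mathcal Q$ has dense $K$-points. By Kleiman transversality, a translate of $\Sigma_K$ misses $\ell$ and meets this cone properly. The intersection projects to a zero-cycle of odd degree on $Q_K$. Springer's theorem gives a section.

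**(2)⇔(3).** The integral Hodge conjecture in degree 4 holds for $Q$, and it is a birational invariant of smooth projective varieties [CTV]. So it holds for $X$. ∎

## References

- [ABBV] A. Auel, M. Bernardara, M. Bolognesi, A. Várilly-Alvarado, *Cubic fourfolds containing a plane and a quintic del Pezzo surface*, Algebr. Geom. 1 (2014).
- [ACG+] B. Alexeev, L. Cavenaghi, G. Galindo, B. Georgiev, L. Katzarkov, P. Martins, *On the atomic decomposition of complete intersection in flag varieties*, arXiv:2609.21914.
- [AKMW] D. Abramovich, K. Karu, K. Matsuki, J. Włodarczyk, *Torification and factorization of birational maps*, J. Amer. Math. Soc. 15 (2002).
- [Ba] W. Balser, *Formal Power Series and Linear Systems of Meromorphic Ordinary Differential Equations*, Springer, 2000.
- [Be] A. Beauville, *Variétés de Prym et jacobiennes intermédiaires*, Ann. Sci. ENS 10 (1977).
- [CKPZ] L. Cavenaghi, L. Katzarkov, D. Pomerleano, Z. Zhang, *An atomic approach to Shokurov's conic-bundle conjecture*, arXiv:2610.41174.
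- [CTV] J.-L. Colliot-Thélène, C. Voisin, *Cohomologie non ramifiée et conjecture de Hodge entière*, Duke Math. J. 161 (2012).
- [Fa] A. Fay, *Quantum cohomology and irrationality of Küchle fourfolds*, arXiv:2611.21576.
- [Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.
- [GGI] S. Galkin, V. Golyshev, H. Iritani, *Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures*, Duke Math. J. 165 (2016).
- [Gu] J. Guéré, *Integral Hodge structures and atoms of fourfolds*, arXiv:2610.40811.
- [HPT1] B. Hassett, A. Pirutka, Yu. Tschinkel, *Stable rationality of quadric surface bundles over surfaces*, Acta Math. 220 (2018).
- [HPT2] B. Hassett, A. Pirutka, Yu. Tschinkel, *Intersections of three quadrics in $\mathbb P^7$*, Surv. Differ. Geom. 22 (2018).
- [Ir1] H. Iritani, *An integral structure in quantum cohomology and mirror symmetry for toric orbifolds*, Adv. Math. 222 (2009).
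- [Ir2] H. Iritani, *Global mirrors and discrepant transformations for toric Deligne–Mumford stacks*, arXiv:1906.00801.
- [Ir3] H. Iritani, *Quantum cohomology of blowups*, arXiv:2307.13555.
- [Ir4] H. Iritani, *Notes on the decomposition theorem for blowups*, arXiv:2604.10028.
- [KKPY] L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, *Birational invariants from Hodge structures and quantum multiplication*, arXiv:2508.05105.
- [Lu] Y. Luke, *The Special Functions and Their Approximations*, vol. I, Academic Press, 1969.
- [Oh] Y. Ohmiya, *Odd-degree cycles and rationality of Peskine sixfolds of discriminant 24*, arXiv:2611.18921.
- [Or] D. Orlov, *Projective bundles, monoidal transformations, and derived categories of coherent sheaves*, Izv. Ross. Akad. Nauk Ser. Mat. 56 (1992).
- [SaSh] F. Sanda, Y. Shamoto, *An analogue of Dubrovin's conjecture*, Ann. Inst. Fourier 70 (2020).
- [Sch] S. Schreieder, *Quadric surface bundles over surfaces and stable rationality*, Algebra Number Theory 12 (2018).
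- [ShSh] Y. Shen, M. Shoemaker, *Quantum spectrum and Gamma structure for standard flips*, arXiv:2502.08762.
- [Wa] W. Wasow, *Asymptotic Expansions for Ordinary Differential Equations*, Interscience, 1965.
- [Zi] A. Zinger, *The genus 0 Gromov–Witten invariants of projective complete intersections*, Geom. Topol. 18 (2014).
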